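\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\OB}{\operatorname{OB}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Gromov's non-squeezing theorem fails for Sobolev homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Gromov, no smooth embedding with symplectic derivative maps a ball into a thinner cylinder. We show that this is false for weakly differentiable embeddings in every dimension $2n\geq 6$. For odd $n$, every ball can be mapped into every cylinder by a volume preserving homeomorphism whose derivative is symplectic almost everywhere and which, together with its inverse, lies in $W^{1,p}$ for all $p<n$. For even $n$ the same holds with $p<n-1$. The proof removes Lagrangian singularities by an infinite iteration based on the flexibility of overtwisted contact structures.
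\end{abstract}

\maketitle

\section{Introduction}

In 1985, Gromov \cite{Gro} proved that the open ball $B^{2n}(R)$ admits a smooth symplectic embedding into the cylinder $Z^{2n}(r)=B^2(r)\times\R^{2n-2}$ only if $R\leq r$. The hypothesis of this non-squeezing theorem is the first order system
\begin{equation}\label{eq:symp}
\varphi^*\omega_0=\omega_0,
\end{equation}
where $\omega_0$ is the standard symplectic form, whereas its conclusion involves no derivatives. It is therefore natural to ask whether the theorem holds for weak solutions of \eqref{eq:symp}.

Let us call a homeomorphism between open subsets of $\R^{2n}$ a \emph{symplectic $W^{1,p}$-homeomorphism} if it belongs to $W^{1,p}$ and satisfies \eqref{eq:symp} almost everywhere. The meaningful range is $p\geq2$. In this range \eqref{eq:symp} also holds in the sense of distributions: if $\lambda_0$ is a smooth primitive of $\omega_0$, then $\varphi^*\lambda_0-\lambda_0$ is locally the differential of a $W^{1,p}$-function. On a ball, $\varphi$ thus preserves the action of $p$-almost every closed curve in the sense of Fuglede \cite{Fug}. The bi-Lipschitz case appears in the work of Buliga \cite{Bul} and Humili\`ere \cite{Hum}. We know of no published answer to the non-squeezing problem for any $p\geq2$.

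Our main result gives a negative answer in all dimensions $2n\geq6$. Set $n^*=n$ if $n$ is odd and $n^*=n-1$ if $n$ is even.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and $R,r>0$. There exists a volume preserving homeomorphism $\varphi$ from $B^{2n}(R)$ onto an open subset of $Z^{2n}(r)$ such that $\varphi$ and $\varphi^{-1}$ belong to $W^{1,p}$ for every $p<n^*$ and $\varphi^*\omega_0=\omega_0$ almost everywhere.
\end{theorem}

In particular, no finite exponent guarantees rigidity in all dimensions.

\begin{corollary}
Non-squeezing fails for symplectic $W^{1,2}$-homeomorphisms in $\R^{2n}$ whenever $n\geq3$. For $2\leq p<\infty$, it fails for symplectic $W^{1,p}$-homeomorphisms whenever $n>p+1$.
\end{corollary}

The closest earlier result is due to Sackel, Song, Varolgunes and Zhu \cite{SSVZ}. They show that a four-dimensional ball can be squeezed by a definite factor once a Lagrangian disc is removed, and that the removed set must always have Minkowski dimension at least two. Their embedding is defined only on the complement of the disc. The point of Theorem~\ref{thm:main} is that $\varphi$ is continuous and injective on the entire ball. On the rigid side, Gromov's theorem passes to uniform limits of smooth symplectic embeddings, so $\varphi$ is not such a limit when $R>r$. M\"uller \cite{Mul} proved an approximate non-squeezing theorem for smooth embeddings which satisfy \eqref{eq:symp} up to a uniformly small error.

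Our method does not decide the range $p\geq n^*$, which includes the bi-Lipschitz case, nor the case $n=2$. The exponent $n$ arises as the codimension of a Lagrangian submanifold.

We now describe the proof. We first construct a singular contactomorphism, called a defect, whose singular set is a union of three Legendrian spheres. It is trivial from the point of view of smooth topology and of almost contact structures, but it can be used to make a Darboux ball overtwisted. The classification of overtwisted structures by Borman, Eliashberg and Murphy \cite{BEM} then shows that any two formally homotopic contact structures are isomorphic up to finitely many small defects. After symplectization, and with the help of a lemma of Guth \cite{Gut}, this gives a squeezing map which is symplectic outside finitely many thin tubes. We call these tubes wires.

The main difficulty is to remove the wires. The same contact statement replaces a defect by smaller ones, but it gives no control on the conformal factor, and hence none on the displacement along a wire. We regain control by embedding a very long piece of the symplectization into the given wire, in the shape of a horn. We then contract the result towards the core of the wire by a factor $\delta$. This multiplies the $p$-energy of everything that we could not estimate by $\delta^{n-p}$, and so the process can be repeated indefinitely.

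Overtwisted structures were used before as a source of symplectic flexibility by Eliashberg and Murphy \cite{EM}. Our defect is a form of regluing along a Liouville hypersurface, as studied by Avdek \cite{Avd}.

The paper is organized as follows. Section~\ref{sec:prelim} states the results that we use. We construct the defect in Section~\ref{sec:model} and prove the contact flexibility statement in Section~\ref{sec:contact}. Wires are introduced in Section~\ref{sec:wires} and removed in Section~\ref{sec:sobolev}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Until the last paragraph of Section~\ref{sec:proof}, $n\geq3$ is odd and $m=n-1$.

\subsection{Conventions}
All manifolds carry Riemannian metrics, and products with $\R$ carry product metrics. Integrals over a symplectic manifold refer to the symplectic volume. A locally Lipschitz map is \emph{symplectic} if it preserves the symplectic form almost everywhere. Since locally bi-Lipschitz maps between manifolds of the same dimension preserve null sets, the chain rule holds for them almost everywhere.

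Contact structures are cooriented. The \emph{symplectization} of a manifold $Y$ with contact form $\alpha$ is $SY=(Y\times\R,d(e^u\alpha))$. A contact embedding $h$ with $h^*\alpha'=e^g\alpha$ lifts to the symplectic embedding $Sh(y,u)=(h(y),u-g(y))$. We call $g$ the \emph{conformal exponent} of $h$.

\subsection{Overtwisted contact structures}
An \emph{almost contact structure} is a cooriented hyperplane field with a conformal class of symplectic forms on it. A path of such structures is called a \emph{formal homotopy}. A contact structure is \emph{overtwisted} if it contains a copy of a certain contact germ along a compact disc of codimension one. We need only the following properties, which are \cite[Theorems 1.1 and 1.2]{BEM} combined with Gray's stability theorem.

\begin{theorem}\label{thm:BEM}
Let $Y$ be a $(2m+1)$-manifold.
\begin{enumerate}
\item An almost contact structure which is contact near a closed set $A\subset Y$ is formally homotopic, relative to a neighborhood of $A$, to a contact structure.
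\item Let $D\subset Y$ be a closed ball. If two contact structures are overtwisted in $\Int D$ and are joined by a formal homotopy compactly supported in $\Int D$, then a diffeomorphism supported in $D$ takes one to the other.
\end{enumerate}
\end{theorem}

A $2m$-dimensional Liouville domain $N$ and an exact symplectomorphism $\phi$ supported in its interior determine a closed contact manifold $\OB(N,\phi)$, the open book with page $N$ and monodromy $\phi$; see \cite{Gir,vK}. It is unchanged if $\phi$ is conjugated or deformed through such maps. Suppose that $N$ is obtained from $N'$ by attaching a Weinstein $m$-handle along the boundary of a Lagrangian disc. Let $\tau$ be the Dehn twist in the resulting Lagrangian sphere, and let $\phi$ be supported in $N'$.

\begin{theorem}\label{thm:OB}
The manifold $\OB(N,\tau\phi)$ is contactomorphic to $\OB(N',\phi)$ \cite{Gir,vK}. The manifold $\OB(N,\tau^{-1}\phi)$ is overtwisted \cite[Theorem 1.1]{CMP}.
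\end{theorem}

\subsection{Large balls in a product}
The following is the Main Lemma of Guth \cite{Gut}, which builds on an observation of Polterovich.

\begin{lemma}\label{lem:Guth}
Let $\Gamma$ be a compact surface of genus one and area one with one boundary component. Every ball $B^4(R)$ embeds symplectically into the product of $\Int\Gamma$ with some disc.
\end{lemma}

\section{The model defect}\label{sec:model}

\subsection{The page}
Let $L_1,L_2,L_3$ be three copies of $S^m$ with a metric which is flat near both poles, and let $N_i\subset T^*L_i$ be the closed disc bundle of a small radius $\eps_0$. Let $N=N_1\cup N_2\cup N_3$ be the plumbing in which the north pole of $L_i$ is identified with the south pole of $L_{i+1}$, in the same way for $i=1,2$. We put $\Sigma=L_1\cup L_2\cup L_3$ and call the two intersection points the \emph{nodes}.

Near a node there are coordinates $(q,\zeta)\in\R^m\times\R^m$ in which the symplectic form is $d\zeta\wedge dq$ and $N=\{\min(|q|,|\zeta|)\leq\eps_0\}$. The canonical $1$-forms of the two sheets are $\zeta\,dq$ and $-q\,d\zeta$. Choose a smooth non-decreasing function $\vartheta$ with $\vartheta(0)=1/2$ and $|\vartheta'|,|\vartheta''|\leq\eta$, which equals $0$ on $(-\infty,-T]$ and $1$ on $[T,\infty)$. Here $\eta$ is a small constant depending only on $m$, and $\eps_0$ is chosen after $T$. Near the nodes put
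$$\lambda=\zeta\,dq-d(\theta\,q\cdot\zeta),\qquad \theta=\vartheta\big(\log(|\zeta|/|q|)\big),$$
and let $\lambda$ be the canonical form elsewhere. This primitive is Lipschitz, and it is smooth away from the nodes. Its Liouville field $X$ is given near a node by
\begin{equation}\label{eq:flow}
\dot q=\theta q+\vartheta'\,\frac{q\cdot\zeta}{|\zeta|^2}\,\zeta,\qquad
\dot\zeta=(1-\theta)\zeta+\vartheta'\,\frac{q\cdot\zeta}{|q|^2}\,q.
\end{equation}
Thus $X$ is Lipschitz, vanishes on $\Sigma$, and points out of $N$. Let $W$ be the completion of $N$, and let $W^\circ$ be $W$ without the nodes. We denote by $\rho_r$ the flow of $X$ at time $\log r$, so that $\rho_r^*\lambda=r\lambda$. The reason for using a non-smooth primitive is the uniform bound in the next lemma.

\begin{lemma}\label{lem:flow}
Let $K\subset W$ be compact. As $r\to0$, the sets $\rho_r(K)$ shrink into any neighborhood of $\Sigma$. There is a constant $C$ such that, for $0<r\leq1$, the map $\rho_r$ is $C$-Lipschitz on $K$ and $|(D\rho_r)^{-1}|\leq C/r$ on $K\cap W^\circ$.
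\end{lemma}

\begin{proof}
After flowing for a finite time we may assume that $K\subset\Int N$. Consider the flow of $-X$ at time $t\geq0$. Outside the two cones $\{e^{-T}\leq|\zeta|/|q|\leq e^T\}$ it is the contraction of the cotangent fibers. This has bounded derivative and never enters a cone. Inside a cone, with $\kappa=q\cdot\zeta/(|q||\zeta|)$, equation \eqref{eq:flow} gives
$$X(\log|q|)=\theta+\vartheta'\kappa^2,\qquad X(\log|\zeta|)=1-\theta+\vartheta'\kappa^2.$$
Hence $|q||\zeta|$ is multiplied by at most $e^{-t}$, and $|(q,\zeta)|$ by at most $Ce^{-t/2}$, as long as the orbit stays in the cone. The first assertion follows.

In the variables $\log|q|$, $q/|q|$, $\log|\zeta|$, $\zeta/|\zeta|$, the derivative of $X$ is bounded by $C_m\eta$. On the cone, the product metric of these variables is comparable to the Euclidean metric divided by $|(q,\zeta)|$. The Euclidean derivative of the flow inside the cone is therefore at most $Ce^{(C_m\eta-1/2)t}$, which is bounded if $C_m\eta\leq1/2$. This proves the Lipschitz bound. The last estimate follows from it and from $\rho_r^*d\lambda=r\,d\lambda$.
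\end{proof}

\subsection{The twist}
Let $\tau_i$ be the Dehn twist in $L_i$, defined using the round metric and supported in $\Int N_i$. Its square moves a covector $\zeta$ by the unit speed geodesic flow for a time $\psi(|\zeta|)$, where $\psi=2\pi$ near $0$ and $\psi$ has small support. In particular, $\tau_i^2$ is the identity near $L_i$ and near both nodes. Put
$$a=\tau_1^2,\quad b=\tau_2^2,\quad k=[\tau_1^2,\tau_2^2]=aba^{-1}b^{-1},\quad k'=[\tau_2^2,\tau_3^2],$$
and define
$$\chi=a\,b\,(k')^{-1}a^{-1}b^{-1}.$$
The twists satisfy the braid relations up to symplectic isotopy \cite{Sei,KS}. For $t=\tau_1\tau_2\tau_3$ we thus have $ta\simeq bt$, and so
\begin{equation}\label{eq:braid}
t\chi\simeq b\,\big(tb(k')^{-1}a^{-1}\big)\,b^{-1}
\quad\text{is conjugate to}\quad
\tau_1^{-1}\,\tau_2\tau_3\tau_2^2(k')^{-1}.
\end{equation}
Sliding a pure braid through $t$ in this way is a device from the theory of finite type knot invariants, see \cite{Sta}.

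Let $\mathcal G$ be the group of pairs $(\phi,\Phi)$ of the following kind. The map $\phi$ is a diffeomorphism of $W^\circ$, and $(\Phi_s)_{0\leq s\leq1}$ is a path of automorphisms of $TW^\circ$ covering $\phi$, with $\Phi_0=D\phi$ and $\Phi_1$ fiberwise symplectic. All these maps are the identity outside a compact set. Compactly supported symplectomorphisms belong to $\mathcal G$, with the constant path.

Every compactly supported isotopy $\phi_\nu$ with $\phi_0=\id$ lifts to a path in $\mathcal G$ with the same support. Indeed, let $\Phi_{\nu,s}$ be $D\phi_{(1-s)\nu}$ followed by parallel transport, for a symplectic connection, along the trajectories from time $(1-s)\nu$ to time $\nu$.

\begin{lemma}\label{lem:formal}
The map $\chi$ is joined to the identity by a path in $\mathcal G$.
\end{lemma}

\begin{proof}
We first straighten a fiber, adapting Seidel's isotopy in dimension four \cite{Sei}. Let $x\in S^m\subset\R^{m+1}$ be the node of $L_1$. Since $m$ is even, $T_xS^m$ has an orthogonal complex structure $i$. For a unit vector $v\in T_xS^m$ and $O\in SO(3)$, the first two columns of the matrix $(x,v,iv)O$ are
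$$O_{1j}x+(O_{2j}+iO_{3j})v,\qquad j=1,2.$$
They form a point of the unit tangent bundle. At least one of the two complex coefficients is non-zero, so this point depends on $v$ by an embedding.

Write a covector at $x$ as $\zeta=|\zeta|v$, using the round metric. Take for $O$ the rotation by the angle $\psi(|\zeta|)$ about a fixed axis, and multiply the second column by $|\zeta|$. We obtain an embedding of the fiber which preserves $|\zeta|$ and is the inclusion where $\psi\in\{0,2\pi\}$. For the third coordinate axis it is the restriction of $a$. For the first coordinate axis its image is the fiber itself.

The set $P=N_1\cap N_2$ is a tubular neighborhood of this fiber in $N_1$. We move the axis, apply isotopy extension, and then use the uniqueness of tubular neighborhoods. This deforms $a$, by an isotopy compactly supported in $\Int N_1\setminus L_1$, to a map $a'$ which preserves both $P$ and the fiber $L_2\cap P$. In the same way we deform $b$, within $\Int N_2\setminus L_2$, to a map $b'$ which preserves $P$ and $L_1\cap P$. We lift both isotopies to $\mathcal G$.

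We now argue as for Milnor's plumbing pairing \cite{Mil}. The set $N_1\setminus P$ is preserved by $a'$, and $b'$ is trivial there. Hence $[a',b']$ is trivial on $N_1\setminus P$, and likewise on $N_2\setminus P$. It is also trivial near $L_1\cap P$, because this set is preserved by $b'$ and $a'$ is trivial near it. Its support therefore lies in an open ball in $W^\circ$, namely a slight enlargement of $P$ with a ray in $L_1$ from the node removed.

After conjugation by a lifted isotopy, the support lies in an arbitrarily small Darboux ball. Hamiltonian isotopies of $W^\circ$ move such a ball off any compact set, so the class of $k$ is central in $\pi_0\mathcal G$. The same construction in $N_2\cup N_3$ represents $k'$ by the same element in another Darboux chart. Two Darboux charts of the connected manifold $W^\circ$ agree near the origin after a Hamiltonian isotopy. Thus $k$ and $k'$ define the same central class, and $[\chi]=[k][k']^{-1}=1$.
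\end{proof}

Since $H^1_c(W)=0$, we have
$$\chi^*\lambda=\lambda-d\sigma$$
with a smooth compactly supported function $\sigma$. For words in the $\tau_i^2$, the corresponding function is constant near each node, and its value there is a homomorphism. As $\chi$ is a product of commutators, $\sigma$ vanishes near the nodes. Conjugating by $\rho_r$ with small $r$, we may assume that $|\sigma|\leq1/10$, and that $\sigma$ and the path of Lemma~\ref{lem:formal} are supported in $\Int N$.

We parametrize this path as $(\chi_w,\Phi_w)$, $w\in\R$, so that it equals the identity for $w\leq0$ and $\chi$ for $w\geq1$. We also fix a smooth function $\beta$ with $\beta=0$ for $w\leq1$, $\beta=1$ for $w\geq2$, and $0\leq\beta'\leq2$.

\subsection{The defect}
Let $J=W\times\R$, $\alpha=dz+\lambda$ and $\xi=\ker\alpha$. We identify $\Sigma$ with $\Sigma\times\{0\}$. By construction, $\lambda=\lambda_1+dH$ with $\lambda_1$ smooth and with $H\in C^{1,1}$ supported near the nodes and vanishing on $\Sigma$. We give $J$ the smooth structure with coordinates $(x,z+H(x))$, in which $\alpha$ is a smooth contact form. It differs from the product structure only along the two vertical lines through the nodes, and the two are locally bi-Lipschitz equivalent.

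Define
$$d_r(x,z)=(\rho_r(x),rz),\qquad c(y,w)=d_{e^w}(y,1),\qquad \hat\chi(y,w)=(\chi(y),w+\sigma(y)).$$
Then $c$ maps $J$ onto $\{z>0\}$, and we have $d_r^*\alpha=r\alpha$, $c^*\alpha=e^w\alpha$ and $\hat\chi^*\alpha=\alpha$. The \emph{model defect} is the map
$$F=c\circ\hat\chi\circ c^{-1}\ \text{ on }\{z>0\},\qquad F=\id\ \text{ on }\{z\leq0\}\setminus\Sigma.$$
The set $c(N\times\R)$ accumulates on $\{z=0\}$ only along $\Sigma$, and $\hat\chi$ is the identity near the vertical lines through the nodes. Hence $F$ is a smooth contactomorphism of $J\setminus\Sigma$. It commutes with $d_r$, and its conformal exponent at $c(y,w)$ is $\sigma(y)$. Replacing $\chi$ by $\chi^{-1}$ replaces $F$ by $F^{-1}$.

Let $K_0$ be the compact set $\Sigma\cup c(N\times(-\infty,2])$.

\begin{proposition}\label{prop:model}
There is a diffeomorphism $f$ of $J$ such that:
\begin{enumerate}
\item $f=\id$ near $\Sigma$ and $f=F$ outside $K_0$;
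\item $f^*\xi$ and $\xi$ are joined by a formal homotopy supported in $K_0$.
\end{enumerate}
The same holds for $F^{-1}$. Moreover, after replacing $\chi$ by $\chi^{-1}$ if necessary:
\begin{enumerate}
\item[(3)] for every non-empty open subset $V$ of a contact $(2m+1)$-manifold, there is a contact embedding $e$ of a neighborhood of $K_0$ into $V$ such that replacing $e_*\xi$ by $e_*f^*\xi$ makes $V$ overtwisted.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $f_0(y,w)=(\chi_w(y),w+\beta(w)\sigma(y))$ is a diffeomorphism of $J$. Let $f=c\circ f_0\circ c^{-1}$ on $\{z>0\}$ and $f=\id$ elsewhere. Then (1) holds.

For (2), consider the bundle maps
$$Df_0=\begin{pmatrix}D\chi_w&\partial_w\chi_w\\ \beta\,d\sigma&1+\beta'\sigma\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}D\chi_w&0\\ \lambda-\chi_w^*\lambda&1\end{pmatrix}.$$
The off-diagonal blocks of $Df_0$ are never both non-zero. We can thus join the two maps through isomorphisms, by first scaling the upper right block to zero and then interpolating linearly. The second map preserves $\alpha$ and induces $D\chi_w$ on $\xi\cong TW$. The path $\Phi_w$ deforms it to a map which also preserves $d\alpha|_\xi$. These deformations are constant outside a compact subset of $(N\cap W^\circ)\times[0,2]$. Pulling back the almost contact structure proves (2). The argument applies equally to $\chi^{-1}$.

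For (3), round the corners of $N$. Three applications of Theorem~\ref{thm:OB} show that $\OB(N,t)$ is the standard sphere. The dilations associated with $\lambda_1$ embed any compact subset of $J$ into a product neighborhood of a page. The maps
$$c_s(y,w)=\Big(\rho_{e^{sw}}(y),\,1+\frac{e^{sw}-1}{s}\Big),\qquad 0\leq s\leq1,$$
are contact embeddings of $W^\circ\times\R$ joining a vertical translation $c_0$ to $c_1=c$. By Gray's theorem, inserting $f^*\xi$ has the same effect as inserting $f_0^*\xi$ in a product slab. This amounts to cutting along a page and regluing by $\hat\chi$, so it multiplies the monodromy by $\chi$ or $\chi^{-1}$, depending on the sign convention.

For the appropriate sign we obtain $\OB(N,t\chi)$. This is overtwisted by \eqref{eq:braid} and Theorem~\ref{thm:OB}, since $\tau_2\tau_3\tau_2^2(k')^{-1}$ is supported in $N_2\cup N_3$. Remove a point outside the modified region and the overtwisted disc. This proves (3) for the standard $\R^{2m+1}$, and every compact subset of that space embeds into $V$.
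\end{proof}

\section{From formal homotopies to contactomorphisms with defects}\label{sec:contact}

\begin{defn}
Let $Y,Y'$ be contact $(2m+1)$-manifolds. Let $e_i$ and $e_i'$ be finitely many contact embeddings of a neighborhood of $\Sigma\subset J$ into $Y$ and $Y'$, such that the \emph{cores} $e_i(\Sigma)$ are pairwise disjoint and so are the cores $e_i'(\Sigma)$. A \emph{contactomorphism with defects} from $Y$ to $Y'$ is a contactomorphism
$$h:Y\setminus\bigcup e_i(\Sigma)\to Y'\setminus\bigcup e_i'(\Sigma)$$
such that $h\circ e_i=e_i'\circ F^{\pm1}$ near $\Sigma$, with a sign depending on $i$.
\end{defn}

The inverse of such a map is of the same kind. So is the composition of two of them, provided that their cores in the middle manifold are disjoint. The conformal exponent of $h$ is bounded near the cores.

\begin{proposition}\label{prop:contact}
Let $\xi_0,\xi_1$ be contact structures on a $(2m+1)$-manifold $Y$, joined by a formal homotopy with compact support in an open set $U$. For every $\eps>0$ there is a contactomorphism with defects $h:(Y,\xi_0)\to(Y,\xi_1)$ which moves points by less than $\eps$, is the identity outside a compact subset of $U$, and whose cores lie in $U$ and have diameter less than $\eps$.
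\end{proposition}

\begin{proof}
Let $\eps'>0$. By slightly enlarging the handles of a fine triangulation, we find closed balls $D_1,\dots,D_l\subset U$ of diameter less than $\eps'$ and closed balls $D_i'\subset\Int D_i$ with the following properties. The interiors of the $D_i'$ cover the support of the homotopy. Each $D_i'$ contains an open ball $V_i$ which meets no other $D_j$. Finally, the list $D_1,\dots,D_l$ splits into at most $2m+2$ consecutive blocks, each consisting of disjoint balls.

Apply Proposition~\ref{prop:model}(3) to $\xi_0$ and to $\xi_1$ in every $V_i$, and call the results $\xi_0'$ and $\xi_1'$. For $j=0,1$, let $E_j$ be the map which equals $e\circ f^{-1}\circ F\circ e^{-1}$ in each of the charts used for $\xi_j$ and is the identity elsewhere. It is a contactomorphism with defects from $(Y,\xi_j)$ to $(Y,\xi_j')$. By Proposition~\ref{prop:model}(2), $\xi_0'$ and $\xi_1'$ are formally homotopic relative to a neighborhood of $A_0=Y\setminus\bigcup\Int D_i'$.

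Put $A_i=A_0\cup D_1'\cup\dots\cup D_i'$ and $\mu_0=\xi_0'$. We construct contact structures $\mu_i$ such that $\mu_i$ is formally homotopic to $\xi_1'$ relative to a neighborhood of $A_i$, and to $\mu_{i-1}$ with compact support in $\Int D_i$.

Let $(\nu_s)_{0\leq s\leq1}$ be the given homotopy from $\mu_{i-1}$ to $\xi_1'$. Let $s(y)$ be a cut-off function supported in $\Int D_i$ and equal to $1$ near $D_i'$. The almost contact structure $y\mapsto\nu_{s(y)}(y)$ has both required homotopy properties, and it is contact near $A_i\cup(Y\setminus\Int D_i)$. Theorem~\ref{thm:BEM}(1), applied relative to this set, gives $\mu_i$. Since $A_l=Y$, we end with $\mu_l=\xi_1'$.

On $V_i$ we have $\mu_{i-1}=\xi_0'$ and $\mu_i=\xi_1'$, and both are overtwisted there. By Theorem~\ref{thm:BEM}(2), a diffeomorphism $G_i$ supported in $D_i$ takes $\mu_{i-1}$ to $\mu_i$. The composition $G=G_l\circ\dots\circ G_1$ takes $\xi_0'$ to $\xi_1'$ and moves points by at most $(2m+2)\eps'$.

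The cores are finite unions of $m$-spheres in a manifold of dimension $2m+1$, and contact vector fields supported in $U$ span every tangent space of $U$. By Sard's theorem, we may compose $G$ with a small contactomorphism supported in $U$ so that it maps the cores of $E_0$ off the cores of $E_1$. Then $h=E_1^{-1}\circ G\circ E_0$ is a contactomorphism with defects. Each factor moves points by at most $C_m\eps'$, and so the cores of $h$ have diameter at most $C_m'\eps'$. It remains to take $\eps'$ small.
\end{proof}

\section{From defects to wires}\label{sec:wires}

\subsection{The model wire}
Let $M=W\times\R\times\R$, with coordinates $(x,z,u)$ and symplectic form $\omega=d\lambda+du\wedge dz$. Define
$$\Psi:SJ\to M,\quad\Psi(x,z,u)=(d_{e^u}(x,z),u),\qquad \Delta_r(x,z,u)=(d_r(x,z),u).$$
Since $\Psi^*(\lambda+dz-z\,du)=e^u\alpha$, the map $\Psi$ is a symplectic, locally bi-Lipschitz homeomorphism. Moreover, $\Delta_r^*\omega=r\omega$.

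For a smooth function $\ell:(0,\infty)\to(0,\infty)$ define $T_\ell$ on $\{z>0\}$ by
\begin{equation}\label{eq:T}
T_\ell\big(\rho_{\ell(z)}(y),z,u\big)=\big(\rho_{\ell(z)}(\chi(y)),\,z,\,u-\ell'(z)\sigma(y)\big).
\end{equation}
In the coordinates $(y,z,u)$, the form $\omega$ has the primitive $\ell\lambda+u\,dz$, and $T_\ell$ changes it by $-d(\ell\sigma)$. Thus $T_\ell$ is symplectic. If $\ell(z)\leq z$, it extends by the identity to a symplectomorphism of $M\setminus(\Sigma\times\R)$. For $\ell(z)=z$ we denote it by $\tilde F$. Substitution shows that
$$\tilde F=\Psi\circ SF\circ\Psi^{-1},\qquad \tilde F\circ\Delta_r=\Delta_r\circ\tilde F.$$
We fill in the singularity by the diffeomorphism $\Theta$ of $M$ which is the identity on $\{z\leq0\}$ and is given elsewhere by
$$\Theta(c(y,w),u)=\big(c(\chi_{w+3}(y),w),\,u-\beta(w+3)\sigma(y)\big).$$
Let $Q=N\times[-1,1]$. The maps $\tilde F$ and $\Theta$ preserve $Q\times\R$ where defined, agree near $\partial Q\times\R$, and change $u$ by at most $1/10$.

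\begin{lemma}\label{lem:energy}
If $p<n$, then $\int_{Q\times I}|D\tilde F^{\pm1}|^p\leq C_p|I|$ for every interval $I$.
\end{lemma}

\begin{proof}
At height $z\in(0,1]$, the map $\tilde F^{\pm1}$ is the identity unless $x\in\rho_z(N)$. This set has volume $Cz^m$. By Lemma~\ref{lem:flow}, the derivative of $y=\rho_z^{-1}(x)$ with respect to $(x,z)$ is at most $C/z$ there. Formula \eqref{eq:T} and Lemma~\ref{lem:flow} then give $|D\tilde F^{\pm1}|\leq C/z$. Finally, $\int_0^1z^{m-p}\,dz$ is finite for $p<m+1=n$.
\end{proof}

\subsection{Wired maps}
For $I=[u_1,u_2]$ of length greater than $2$, put $I^-=[u_1+1,u_2-1]$.

\begin{defn}
Let $\mathcal X,\mathcal X'$ be symplectic $2n$-manifolds, let $K\subset\mathcal X$ be compact, and let $\varphi:K\to\mathcal X'$ be a bi-Lipschitz embedding. A \emph{wire} of $\varphi$ is a pair of bi-Lipschitz embeddings $A:Q\times I\to\mathcal X$ and $A':Q\times I\to\mathcal X'$ which pull the symplectic forms back to the same positive constant multiple of $\omega$, and which satisfy:
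\begin{enumerate}
\item[(W1)] $A^{-1}(K)\subset Q\times I^-$;
\item[(W2)] $\varphi\circ A=A'\circ\Theta^{\pm1}$ on $A^{-1}(K)$, for one of the signs;
\item[(W3)] $\varphi(K\setminus\im A)\cap\im A'=\emptyset$.
\end{enumerate}
We call $\varphi$ \emph{wired} if it is given with finitely many wires, with pairwise disjoint images in $\mathcal X$ and in $\mathcal X'$, and is symplectic outside them.
\end{defn}

The \emph{cells} of a wire are the images of the sets $Q\times[u-1,u+1]$, $u\in I^-$, under $A$ and under $A'$. Its \emph{$p$-weight} is $\Lambda^p\vol(\im A)$, where
$$\Lambda=\max\big\{\|DA'\|_\infty\|DA^{-1}\|_\infty,\ \|DA\|_\infty\|D(A')^{-1}\|_\infty\big\}\geq1.$$
Note that $\im A$ and $\im A'$ have the same volume.

\begin{lemma}\label{lem:wire}
Let $h:Y\to Y'$ be a contactomorphism with defects whose conformal exponent is bounded. Let $U_i$ and $U_i'$ be neighborhoods of its cores. There is a constant $L$ with the following property. For every compact interval $I$ and every compact set $K\subset Y\times I$, there is a wired map $\varphi:K\to SY'$ with one wire for each defect such that:
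\begin{enumerate}
\item $\varphi=Sh$ outside the wires, and $\varphi$ changes $u$ by at most $L$;
\item the images of the $i$-th wire lie in $U_i\times(I+[-L,L])$ and $U_i'\times(I+[-L,L])$;
\item the coordinate $u$ varies by at most $L$ on each cell.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the $U_i$ are disjoint, and likewise the $U_i'$. Restrict $e_i,e_i'$ to a compact neighborhood of $\Sigma$ which they map into $U_i,U_i'$, and let $L_0\geq1$ bound their conformal exponents. Let $I_1=I+[-L_0-1,L_0+1]$. For small $\delta$, the maps
$$A=Se_i\circ\Psi^{-1}\circ\Delta_\delta,\qquad A'=Se_i'\circ\Psi^{-1}\circ\Delta_\delta$$
are defined on $Q\times(I_1+[-2,2])$ and satisfy $Sh\circ A=A'\circ\tilde F^{\pm1}$ on $(Q\setminus\Sigma)\times(I_1+[-1,1])$. They change $u$ by at most $L_0$. The $i$-th wire is their restriction to $Q\times I_1$, and (W1) holds by the choice of $I_1$.

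Define $\varphi$ by (W2) on the wires and by $Sh$ elsewhere. The two definitions agree near the boundary of a wire, so $\varphi$ is locally bi-Lipschitz. If $x\in K$ and $Sh(x)\in A'(Q\times I_1)$, then $x\in A(Q\times(I_1+[-1,1]))$, and hence $x\in A(Q\times I_1^-)$. This proves (W3). It follows that $\varphi$ is injective, and thus bi-Lipschitz on the compact set $K$. Properties (1)--(3) hold with a constant depending only on $L_0$ and $h$.
\end{proof}

\section{From wires to Sobolev homeomorphisms}\label{sec:sobolev}

For a bi-Lipschitz embedding $\varphi$ of a compact set $K$ we write
$$\mathcal E_p(\varphi)=\int_K|D\varphi|^p+\int_{\varphi(K)}|D\varphi^{-1}|^p.$$

\subsection{Refining a wire}

\begin{proposition}\label{prop:refine}
Let $I$ be a compact interval of length greater than $2$, let $\eps>0$ and $1\leq p_0<n$, and fix a sign. There is a wired map $\gamma:Q\times I^-\to M$ with values in $Q\times I$ such that:
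\begin{enumerate}
\item $\gamma=\Theta^{\pm1}$ near $\partial Q\times I^-$, and $\gamma$ changes $u$ by at most $1/2$;
\item the wires of $\gamma$ lie in $Q\times I$, and their cells have diameter less than $\eps$;
\item the $p_0$-weights of the wires have sum less than $\eps$;
\item $\mathcal E_p(\gamma)\leq C_p|I|$ for $1\leq p\leq p_0$, where $C_p$ is independent of $I$, $\eps$ and $p_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat the positive sign. For the negative sign, replace $\chi$ by $\chi^{-1}$ in the definitions of $f$ and $T_\ell$.

\emph{Step 1: the horn.} We first construct a wired map $\gamma_1$ satisfying (1) and (2). Let $\eps_1>0$. Apply Proposition~\ref{prop:contact} to $\xi$ and $f^*\xi$ on $J$, and compose the result with $f$. We obtain a contactomorphism with defects $h$ of $(J,\xi)$ whose cores have neighborhoods $U_i,U_i'$ of diameter less than $\eps_1$.

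There are compact sets $K_1\subset K_2$, independent of small $\eps_1$, such that $h=F$ outside $K_1$, and such that $K_2$ contains the image of $K_1$ under $h$ and all the sets $U_i,U_i'$. In particular, $h$ has bounded conformal exponent. Let $L$ be the constant of Lemma~\ref{lem:wire}.

For $0<\eps_2<1$ and $u_0\in\R$, consider the symplectic, locally bi-Lipschitz homeomorphism
$$\Xi:SJ\to M,\qquad\Xi(x,z,v)=\big(\rho_{e^v}(x),\ e^vz/\eps_2,\ \eps_2v+u_0\big).$$
By \eqref{eq:T}, it conjugates $SF$ to $T_{\ell_0}$, where $\ell_0(z)=\eps_2z$. We choose $\eps_2$ so that $\eps_2L\leq\min(\eps_1,1/2)$. Then we take $u_0$ very large, so that $v$ is very negative on $\Xi^{-1}(\{u\in I\})$. By Lemma~\ref{lem:flow}, the part of the horn $\Xi(K_2\times\R)$ over $I$ then lies in $\Int N\times(-1/4,1/4)\times I$.

Let $\varphi$ be the wired map given by Lemma~\ref{lem:wire} on the compact set $\Xi^{-1}(Q\times I^-)$. Choose a smooth function $\ell$ with $0<\ell(z)\leq z$ and $|\ell'|\leq5$, such that $\ell=\ell_0$ for $z\leq1/2$ and $\ell(z)=z$ for $z\geq3/4$. The map $T_\ell\circ T_{\ell_0}^{-1}$ is the identity for $z\leq1/2$, so it extends to a symplectomorphism of $M$. Hence
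$$\gamma_1=(T_\ell\circ T_{\ell_0}^{-1})\circ\Xi\circ\varphi\circ\Xi^{-1}$$
is wired, and its wires are the images of those of $\varphi$ under $\Xi$. They lie in the part of the horn over $I$.

Outside the wires and $\Xi(K_1\times\R)$ we have $\gamma_1=T_\ell$. This map preserves $Q\times\R$, changes $u$ by at most $5/10$, and equals $\tilde F$ near $\partial Q\times\R$. The remaining points are mapped into the horn, and their coordinate $u$ changes by at most $\eps_2L$. Thus $\gamma_1$ takes values in $Q\times I$ and satisfies (1).

A cell of $\varphi$ lies in the product of a subset of $K_2$ of diameter less than $\eps_1$ with an interval of length $L$. By Lemma~\ref{lem:flow}, its image under $\Xi$ has diameter at most
$$C\eps_1+L\sup|X(\rho_{e^v}(x))|+C\sup e^v/\eps_2+\eps_2L.$$
Here the suprema are over $(x,z)\in K_2$ and $\eps_2v+u_0\in I$, and $C$ depends only on $K_2$. Both suprema tend to $0$ as $u_0\to\infty$, because $X$ vanishes on $\Sigma$. We can therefore make the cells of $\gamma_1$ as small as we wish.

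\emph{Step 2: contraction.} Fix $\gamma_1$. For $0<\delta<1/2$ define
$$\gamma_\delta=\begin{cases}\Delta_\delta\circ\gamma_1\circ\Delta_\delta^{-1}&\text{on }\Delta_\delta(Q\times I^-),\\ \tilde F&\text{on the rest of }Q\times I^-.\end{cases}$$
The map $\tilde F$ commutes with $\Delta_\delta$ and preserves the complement of $\Delta_\delta(Q\times\R)$. Hence $\gamma_\delta$ is a wired map with wires $(\Delta_\delta\circ A,\Delta_\delta\circ A')$, where $(A,A')$ runs over the wires of $\gamma_1$. It satisfies (1).

By Lemma~\ref{lem:flow}, $\Delta_\delta$ is $C$-Lipschitz on $Q\times\R$ with $C$ independent of $\delta$. So (2) holds for all $\delta$ if the cells of $\gamma_1$ were chosen smaller than $\eps/C$.

Moreover, $|(D\Delta_\delta)^{-1}|\leq C/\delta$, and $\Delta_\delta$ multiplies volumes by $\delta^n$. The sum of the $p_0$-weights is therefore at most $C(\gamma_1)\delta^{n-p_0}$. The same bound holds for the contribution of $\Delta_\delta(Q\times I^-)$ to $\mathcal E_p(\gamma_\delta)$, for all $p\leq p_0$. By Lemma~\ref{lem:energy}, the rest contributes at most $2C_p|I|$. Thus $\gamma=\gamma_\delta$ satisfies (3) and (4) for small $\delta$.
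\end{proof}

\subsection{Passing to the limit}

\begin{proposition}\label{prop:limit}
Let $\varphi_0:K\to\mathcal X'$ be wired. There is a continuous, injective, volume preserving map $\varphi:K\to\mathcal X'$ which equals $\varphi_0$ outside the wires and maps $K\cap\im A$ into $\im A'$ for each wire $(A,A')$. Its restriction to $\Int K$ and the inverse of this restriction belong to $W^{1,p}_{\mathrm{loc}}$ for all $p<n$, and $D\varphi$ is symplectic almost everywhere in $\Int K$.
\end{proposition}

\begin{proof}
Let $p_j=n-1/(j+1)$. Given a wired map $\varphi_j$, define $\varphi_{j+1}=A'\circ\gamma\circ A^{-1}$ on $K\cap\im A$ for each of its wires, with $\gamma$ from Proposition~\ref{prop:refine} for the exponent $p_{j+1}$. Let $\varphi_{j+1}=\varphi_j$ elsewhere. This map is well defined by (W1), locally bi-Lipschitz by (W2), and injective by (W3). It is wired, and its wires are those of the maps $\gamma$ composed with $A$ and $A'$.

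By choosing $\eps\leq1/2$ small enough each time, we arrange that for $j\geq1$ the cells of $\varphi_j$ have diameter less than $2^{-j}$ and the $p_j$-weights of its wires have sum less than $2^{-j}$.

Suppose that $x\in K$ lies in a wire of $\varphi_j$, say $x\in A(Q\times\{u\})$. Put $Q_j(x)=A'(Q\times[u-1,u+1])$. This cell contains $\varphi_j(x)$ and $\varphi_{j+1}(x)$. If $x$ also lies in a wire of $\varphi_{j+1}$, then $Q_{j+1}(x)\subset Q_j(x)$, since $\gamma$ changes $u$ by at most $1/2$ and has cells of diameter at most $1/2$. Consequently $\varphi_i(x)\in Q_j(x)$ for all $i\geq j$. If $x$ lies in no wire of $\varphi_j$, then $\varphi_i(x)=\varphi_j(x)$ for all $i\geq j$. The maps $\varphi_j$ therefore converge uniformly to a continuous map $\varphi$, and $\varphi(x)\in Q_j(x)$ whenever this cell is defined.

To prove injectivity, let $x\neq x'$, and choose $j\geq1$ such that their distance exceeds $2^{1-j}$. If neither point lies in a wire of $\varphi_j$, then $\varphi$ agrees with the injective map $\varphi_j$ at both. If exactly one does, their images differ by (W3). If both do and $Q_j(x)$ meets $Q_j(x')$, then the two points lie in the same wire and their cells in $\mathcal X$ meet. This contradicts the choice of $j$. Hence $\varphi(x)\neq\varphi(x')$.

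The points which lie in a wire of every $\varphi_j$ form a compact null set, and its image is null as well. Near every other point, $\varphi$ agrees with some $\varphi_j$ and is bi-Lipschitz and symplectic. So $\varphi$ preserves volume and has symplectic derivative almost everywhere.

Finally, let $p<n$. If $j\geq1$ and $p_j\geq p$, the chain rule and Proposition~\ref{prop:refine}(4) give
$$\mathcal E_p(\varphi_{j+1})\leq\mathcal E_p(\varphi_j)+\frac{C_p}{\vol(Q\times[0,1])}\sum\Lambda^p\vol(\im A)\leq\mathcal E_p(\varphi_j)+C_p'2^{-j},$$
where the sum is over the wires of $\varphi_j$. The energies are bounded, and hence $\varphi\in W^{1,p}_{\mathrm{loc}}(\Int K)$. The set $\varphi(\Int K)$ is open by invariance of domain. By the stability of the local degree, each of its compact subsets lies in $\varphi_j(\Int K)$ for large $j$, and $\varphi_j^{-1}\to\varphi^{-1}$ uniformly there. The same energy bound shows that $\varphi^{-1}\in W^{1,p}_{\mathrm{loc}}$.
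\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We construct a single periodic map which sends a region containing arbitrarily large balls into a fixed cylinder.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n$ be odd and $\T=\R/\Z$. Regard the surface $\Gamma$ of Lemma~\ref{lem:Guth} as a Liouville domain, with completion $(\hat\Gamma,\lambda_\Gamma)$. Consider the contact manifolds
\begin{align*}
Y_0&=\hat\Gamma\times T^*\T^{m-1}\times\T, &\alpha_0&=\lambda_\Gamma+\zeta\,dq+dz,\\
Y_1&=T^*\T^m\times\T, &\alpha_1&=\zeta\,dq+ds.
\end{align*}
The torus $\T^m$ acts on $Y_0$ by translating $(q,z)$ and on $Y_1$ by translating $q$. Both actions preserve the contact forms. Accordingly we write
$$Y_0=\T^m\times(\hat\Gamma\times\R^{m-1}),\qquad Y_1=\T^m\times(\R^m\times\T).$$

Since $\hat\Gamma$ embeds in $\R^3$ and $m\geq2$, the manifold $\hat\Gamma\times\R^{m-1}$ embeds as an open subset of $\R^m\times\T$. We use this to regard $Y_0$ as an invariant open subset of $Y_1$. After reflecting a coordinate of $\R^{m-1}$ if necessary, $\xi_0=\ker\alpha_0$ and $\xi_1=\ker\alpha_1$ induce the same orientation of $Y_0$. Invariant almost contact structures with this orientation are sections of a bundle over $\hat\Gamma\times\R^{m-1}$. The base is homotopy equivalent to a graph, and the fiber to the connected and simply connected space $SO(2m+1)/U(m)$. Hence $\xi_0$ and $\xi_1$ are formally homotopic on $Y_0$.

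Let $Y_*=\T^m\times\Gamma\times[-1,1]^{m-1}$. Cutting off the homotopy and applying Theorem~\ref{thm:BEM}(1), we find a contact structure $\xi_2$ on $Y_0$ which equals $\xi_0$ near $Y_*$ and is joined to $\xi_1$ by a compactly supported formal homotopy. Choose a contact form for $\xi_2$ which equals $\alpha_0$ near $Y_*$ and $\alpha_1$ outside a compact set.

Proposition~\ref{prop:contact} gives a contactomorphism with defects from $(Y_0,\xi_2)$ to $(Y_0,\xi_1)$ with bounded conformal exponent. Apply Lemma~\ref{lem:wire} to it with $K=Y_*\times[0,1]$, and then apply Proposition~\ref{prop:limit}. We obtain a continuous injection
$$\varphi:\big(Y_*\times[0,1],\,d(e^u\alpha_0)\big)\to\big(Y_1\times\R,\,d(e^u\alpha_1)\big)$$
with the properties listed there. By compactness, its image lies in $\{u<u_1\}$ for some $u_1$.

We may take the displacement, the cores and the neighborhoods $U_i,U_i'$ so small that $\varphi$ moves the $\T^m$-coordinate by less than $1/4$. Then $\varphi$ lifts to a $\Z^m$-equivariant map $\tilde\varphi$ between the coverings in which $\T^m$ is replaced by $\R^m$. This lift is again injective.

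The lift takes values in $T^*\R^m\times\T\times(-\infty,u_1)$. The map
$$(q,\zeta,s,u)\mapsto\big(\sqrt{e^u/\pi}\;e^{2\pi is},\,q,\,e^u\zeta\big)$$
embeds this manifold symplectically into the cylinder $Z^{2n}(r_1)$, where $\pi r_1^2=e^{u_1}$.

The interior of the domain of $\tilde\varphi$ is $V\times\R\times(0,1)$, where $V=\Int\Gamma\times\R^{m-1}\times(-1,1)^{m-1}$. Apply the analogue of $\Psi$ for the Liouville manifold $\hat\Gamma\times T^*\R^{m-1}$. The forward Liouville flow maps $V$ onto a set containing $V$. Hence the interior of the domain contains a symplectic copy of the product of $\Int\Gamma$ with $m$ infinite planar strips. Every disc embeds symplectically into such a strip, and $B^{2n}(R_1)\subset B^4(R_1)\times B^2(R_1)^{n-2}$. By Lemma~\ref{lem:Guth}, every closed ball in $\R^{2n}$ therefore admits a smooth symplectic embedding into the interior of the domain of $\tilde\varphi$.

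Composing these maps, we obtain for every $R_1$ a volume preserving homeomorphism from $B^{2n}(R_1)$ onto an open subset of $Z^{2n}(r_1)$ whose derivative is symplectic almost everywhere. It belongs to $W^{1,p}$ for all $p<n$, and so does its inverse, because the closed ball is compact. Take $R_1=Rr_1/r$ and conjugate by the dilation with factor $r/r_1$. This proves the theorem for odd $n$.

If $n\geq4$ is even, let $\varphi$ be the map just constructed in dimension $2n-2$. The restriction of $\varphi\times\id_{\R^2}$ to $B^{2n}(R)$ has the required properties for all $p<n-1$.
\end{proof}

\begin{thebibliography}{SSVZ}

\bibitem[Avd]{Avd} R.~Avdek, \emph{Liouville hypersurfaces and connect sum cobordisms}, J. Symplectic Geom. 19 (2021).

\bibitem[BEM]{BEM} M.~S.~Borman, Y.~Eliashberg, E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015), 281--361.

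\bibitem[Bul]{Bul} M.~Buliga, \emph{Volume preserving bi-Lipschitz homeomorphisms on the Heisenberg group}, arXiv:math/0205039.

\bibitem[CMP]{CMP} R.~Casals, E.~Murphy, F.~Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. 32 (2019), 563--604.

\bibitem[EM]{EM} Y.~Eliashberg, E.~Murphy, \emph{Making cobordisms symplectic}, J. Amer. Math. Soc. 36 (2023).

\bibitem[Fug]{Fug} B.~Fuglede, \emph{Extremal length and functional completion}, Acta Math. 98 (1957), 171--219.

\bibitem[Gir]{Gir} E.~Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM Beijing 2002, Vol.~II, 405--414.

\bibitem[Gro]{Gro} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem[Gut]{Gut} L.~Guth, \emph{Symplectic embeddings of polydisks}, Invent. Math. 172 (2008), 477--489.

\bibitem[Hum]{Hum} V.~Humili\`ere, \emph{The Calabi invariant for some groups of homeomorphisms}, arXiv:0811.3133.

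\bibitem[KS]{KS} M.~Khovanov, P.~Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. 15 (2002), 203--271.

\bibitem[vK]{vK} O.~van Koert, \emph{Lecture notes on stabilization of contact open books}, M\"unster J. Math. 10 (2017).

\bibitem[Mil]{Mil} J.~Milnor, \emph{Differentiable structures on spheres}, Amer. J. Math. 81 (1959), 962--972.

\bibitem[Mul]{Mul} S.~M\"uller, \emph{Epsilon-non-squeezing and $C^0$-rigidity of epsilon-symplectic embeddings}, arXiv:1805.01390.

\bibitem[SSVZ]{SSVZ} K.~Sackel, A.~Song, U.~Varolgunes, J.~J.~Zhu, \emph{On certain quantifications of Gromov's nonsqueezing theorem}, with an appendix by J.~Brendel, Geom. Topol. 28 (2024), 1113--1152.

\bibitem[Sei]{Sei} P.~Seidel, \emph{Lagrangian two-spheres can be symplectically knotted}, J. Differential Geom. 52 (1999), 145--171.

\bibitem[Sta]{Sta} T.~Stanford, \emph{Vassiliev invariants and knots modulo pure braid subgroups}, arXiv:math/9805092.

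\end{thebibliography}

\end{document}
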